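\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\EE{\mathbb E}
\def\HH{\mathbf H}\def\E{\mathscr E}\def\D{\mathscr D}\def\C{\mathscr C}
\def\G{\mathscr G}\def\X{\mathscr X}\def\W{\mathscr W}\def\Sc{\mathscr S}
\def\F{\mathscr F}\def\dd{\mathrm d}\def\e{\mathrm e}\def\vv{\varepsilon}
\def\pp{\partial}\def\nn{\nabla}\def\supp{\mathrm{supp}\,}

\title{{\bf Stochastic Heat Equations with Values in a Manifold with a H\"older Continuous Metric}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the stochastic heat equation (SHE) for loops in a closed manifold for every Riemannian metric of class $C^\alpha$, $\alpha>0$. The process is ergodic on each homotopy class. In equilibrium it is the limit in law of the SHE along every $C^\alpha$-bounded smoothing of the metric, and also of lattice Langevin dynamics. The range $\alpha>0$ is optimal: for bounded measurable metrics, both the closability of the Dirichlet form and the convergence can fail.
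\end{abstract}

\section{Introduction}

A random string in a Riemannian manifold $(M,g)$ moves by the harmonic map heat flow perturbed by space-time white noise. In coordinates its equation is formally
\begin{equation}\label{she}
\pp_tu^i=\tfrac12\big(\pp_s^2u^i+\Gamma^i_{jk}(u)\,\pp_su^j\pp_su^k\big)+\sigma^i_l(u)\,\xi_l,
\qquad \sigma^i_l\sigma^j_l=g^{ij},
\end{equation}
and its equilibrium should be the Brownian loop measure. Funaki \cite{Fun92} treated noise that is regular in space. For white noise there are two constructions. Hairer \cite{Hai16} and Bruned, Gabriel, Hairer and Zambotti \cite{BGHZ} solve \eqref{she} locally in time by regularity structures. R\"ockner, Wu, Zhu and Zhu \cite{RWZZ17,RWZZ20} obtain a global reversible process from the $L^2$-Dirichlet form; see \cite{CWZZ} for infinite strings.

Both constructions differentiate the metric several times. The first expands the coefficients to high order, and \cite{BGHZ} expects the reversible equation to carry an extra drift proportional to the gradient of the scalar curvature. The second uses stochastic parallel transport and Driver's integration by parts formula \cite{Dri92}, which contains the Ricci tensor. Yet the loop measure and the $L^2$-energy are defined without any derivative of $g$. Scaling suggests where the true boundary lies: zooming in makes a $C^\alpha$ metric flat at a polynomial rate when $\alpha>0$, and preserves the class of bounded measurable metrics.

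A second question is whether the process of \cite{RWZZ17} is the limit of natural approximations. In \cite[Section 4]{RWZZ20} the convergence of finite-dimensional dynamics is discussed only heuristically. The obstacle identified there is that Mosco convergence of the forms generally requires a uniqueness theorem for the limit.

We answer both questions for free loops in a closed manifold.
\begin{enumerate}
\item[$(1)$] For every metric of class $C^\alpha$, $\alpha>0$, the $L^2$-form is closable. It defines a conservative diffusion on continuous loops, ergodic on each free homotopy class (Theorems \ref{T1} and \ref{T2}).
\item[$(2)$] The stationary process depends continuously on the metric, for uniform convergence within bounded subsets of $C^\alpha$. It is also the limit of the lattice Langevin dynamics with heat kernel action. The metric may be smoothed and the lattice refined simultaneously, at arbitrary rates (Theorem \ref{T3}).
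\item[$(3)$] Both statements fail for $\alpha=0$. There are uniformly elliptic measurable metrics on $\T^2$ whose form is not closable. There are also uniformly elliptic smooth metrics which tend to the flat one in every $L^p$, $p<\infty$, and whose loop measures converge, while one coordinate of the string stops moving (Theorem \ref{T4}).
\end{enumerate}
Thus the stationary SHE extends uniquely, by continuity, to metrics for which the Christoffel symbols are only distributions and the curvature is undefined.

For comparison, the results on rough coefficients known to us concern equations without the quadratic term of \eqref{she}. Han \cite{Han26} proves weak uniqueness for nondegenerate H\"older noise coefficients. Butkovsky and Mytnik \cite{BM24} prove it for additive noise and drifts of regularity above $-3/2$. Those results need no reversibility. Ours do, but they reach drifts of regularity $\alpha-3$ (Remark \ref{R3}). For discretisations of the generalised KPZ equation by regularity structures see \cite{BN22}, and for Mosco convergence of gradient forms with non-convex potentials on linear spaces see \cite{GW24}.

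In place of integration by parts we use L\'evy's midpoint construction. Averaging out the midpoints of a lattice of mesh $\delta$ increases the $L^2$-gradient by a factor at most $1+C\delta^\beta$, and the product of these factors converges. The error is a covariance, which we bound by a conditional Poincar\'e inequality as in the two-scale method of \cite{GOVW}. In the other direction, averaging over all translates of the lattice turns a lattice function into a function of the loop with exactly the same energy. These two operations together give Mosco convergence. The counterexample uses correctors of the kind introduced by Varadhan for non-gradient systems \cite{Var93}. We iterate them over many scales, in the spirit of the laminates and Baire category arguments of \cite{AFS}.

Section 2 constructs the process from a gradient estimate, which is proved in Section 3. Section 4 proves convergence and Section 5 gives the counterexamples.

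\section{A Diffusion Process on Loop Space}

Let $M$ be a closed connected smooth manifold of dimension $d$, with a fixed embedding in $\R^N$. We write $|\cdot|$ for the Euclidean norm, $\dd x$ for the surface measure and $\nn$ for the Euclidean tangential gradient. A metric $g$ is encoded by the symmetric $N\times N$ matrices $a(x)$ which vanish on the normal spaces and satisfy $|\dd f|_g^2=\nn f\cdot a\nn f$. Put $\|v\|_x^2=v\cdot a(x)v$. We allow any reference measure $m(x)\dd x$, the Riemannian volume being the main example.

For $\alpha\in(0,1)$ and $\Lambda\geq1$, let $\G=\G(\alpha,\Lambda)$ be the set of pairs $(a,m)$ with
\begin{gather}
\Lambda^{-1}|v|^2\le\|v\|_x^2\le\Lambda|v|^2\quad(v\in T_xM),\qquad \Lambda^{-1}\le m\le\Lambda,\label{ell}\\
|a(x)-a(y)|+|m(x)-m(y)|\le\Lambda|x-y|^\alpha.\notag
\end{gather}
In Sections 2--4, constants depend only on $M,\alpha,\Lambda$ unless indicated otherwise.

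Let $p_t(x,y)$ be the heat kernel, with respect to $m\,\dd x$, of the form $\frac12\int\|\nn f\|_x^2\,m\,\dd x$. Let $\rho$ be the distance of $g$. We use the following known facts \cite{SC92,St}. They need only \eqref{ell}, provided $\rho$ is read as the intrinsic distance when $a$ is merely measurable. The kernels are locally H\"older continuous on $(0,\infty)\times M^2$, uniformly in $(a,m)$. For $t\le1$ and $\vv>0$,
\begin{equation}\label{gauss}
p_t(x,y)\ge C^{-1}t^{-d/2}\e^{-C|x-y|^2/t},\qquad
(p_t+t|\pp_tp_t|)(x,y)\le C_\vv t^{-d/2}\e^{-(1-\vv)\rho(x,y)^2/2t}.
\end{equation}

Let $S^1=\R/\Z$, and give $LM=C(S^1;M)\subset\X=C(S^1;\R^N)$ the uniform topology. The Brownian loop measure $\mu$ is the probability measure on $LM$ whose marginal at times $s_1<\dots<s_q<s_{q+1}=s_1+1$ is
$$Z^{-1}\prod_{i=1}^qp_{s_{i+1}-s_i}(x_i,x_{i+1})\,m(x_i)\dd x_i,\qquad x_{q+1}=x_1,\quad Z=\int p_1(x,x)m(x)\dd x.$$
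It is invariant under rotations of $S^1$, and \eqref{gauss} gives
\begin{equation}\label{tail}
\mu(|\gamma_s-\gamma_{s'}|\ge r)\le C\e^{-r^2/(C|s-s'|)}.
\end{equation}

Let $\HH=L^2(S^1;\R^N)$. Denote by $\C$ the algebra of $C^1$ functions $F:\X\to\R$ whose derivative is given by a map $\pp F:\X\to\HH$ that is continuous and bounded on bounded sets. For $\gamma\in LM$, let $DF(\gamma)(s)$ be the projection of $\pp F(\gamma)(s)$ on $T_{\gamma_s}M$. It depends only on $F|_{LM}$. The $L^2$-form is
$$\E(F)=\frac12\int\Gamma(F)\,\dd\mu,\qquad \Gamma(F)(\gamma)=\int_{S^1}\|DF(\gamma)(s)\|_{\gamma_s}^2\dd s,\qquad F\in\C.$$

The class $\C$ contains the cylinder functions $\F C_b^1$ of \cite{RWZZ20}, namely the $C^1$ functions of finitely many integrals $\int h(s,\gamma_s)\dd s$. Conversely, let $S_n$ be the Fej\'er means and $F\in\C$. Then $F\circ S_n\in\F C^1_b$, and $F(S_n\gamma)\to F(\gamma)$ and $S_n\pp F(S_n\gamma)\to\pp F(\gamma)$ boundedly on $LM$. So $D$ has the same graph closure on the two classes. In particular, for smooth $g$ with its volume we are dealing with the free loop form of \cite{RWZZ17,RWZZ20}.

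\begin{thm}\label{T1}
For every $(a,m)\in\G$ the form $(\E,\C)$ is closable in $L^2(\mu)$. Its closure $(\E,\D(\E))$ is a local quasi-regular Dirichlet form on $LM$.
\end{thm}

\begin{thm}\label{T2}
There is a conservative diffusion $(u_t)_{t\ge0}$ on $LM$ properly associated with $(\E,\D(\E))$. For $F\in\D(\E)$, the martingale in the Fukushima decomposition of $F(u_t)$ has quadratic variation $\int_0^t\Gamma(F)(u_r)\dd r$. For $F\in L^2(\mu)$, the semigroup $T_tF$ converges in $L^2(\mu)$, as $t\to\infty$, to the conditional expectation of $F$ given the free homotopy class.
\end{thm}

The proofs compare $\E$ with its lattice versions. Put $\delta_j=2^{-j}$ and $M_j=M^{\Z/2^j\Z}$. Let $\pi_j\gamma=(\gamma_{i\delta_j})_i$, and let $\mu_j$ be the law of $\pi_j$ under $\mu$. It has a positive continuous density. For $f\in C^1(M_j)$ and $\varphi\in C^1(S^1;\R^N)$ set
$$\Gamma_j(f)=\delta_j^{-1}\sum_i\|\nn_if\|_{x_i}^2,\qquad
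\E_j(f)=\frac12\int\Gamma_j(f)\dd\mu_j,\qquad
\pp_\varphi f=\sum_i\varphi(i\delta_j)\cdot\nn_if.$$
The form $\E_j$ is closed on $H^1(M_j)$. The index $j=\infty$ refers to $LM$, $\mu$, $\Gamma$, $\E$ and $\pp_\varphi F=\langle\varphi,DF\rangle_\HH$. Let $\iota_j:M_j\to\X$ be linear interpolation. Let $D_jf\in\HH$ be the step function equal to $\delta_j^{-1}\nn_if$ on $[i\delta_j,(i+1)\delta_j)$.

\begin{lem}\label{L0}
Let $F\in\C$. Then $|D_j(F\circ\iota_j)(x)|_\HH\le|\pp F(\iota_jx)|_\HH$. If $j_n\to\infty$ and $\gamma^n\to\gamma$ in $LM$, then $D_{j_n}(F\circ\iota_{j_n})(\pi_{j_n}\gamma^n)\to DF(\gamma)$ in $\HH$.
\end{lem}

\begin{proof}
On the $i$-th interval, $D_j(F\circ\iota_j)(x)$ is the projection on $T_{x_i}M$ of the average of $\pp F(\iota_jx)$ against the $i$-th hat function. These averaging operators are contractions of $\HH$ and converge strongly to the identity. Since $\iota_{j_n}\pi_{j_n}\gamma^n\to\gamma$ and $\pp F$ is continuous, the claim follows.
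\end{proof}

For a constant $K$ to be chosen, put $R_j=K\sqrt{j\delta_j}$ and
$$\Omega_j=\{x\in M_j:\max_i|x_{i+1}-x_i|<R_j\},\qquad
B_j=\{x\in M_j:\max_i|x_{i+1}-x_i|\ge R_j/4\}.$$
Here is the main estimate.

\begin{prp}\label{key}
Let $\beta=\alpha^2/8$. There are $K,C,k_0$ such that, for $k_0\le k<n\le\infty$, we have $\mu_k(B_k)\le\delta_k^5$, and there is a Markov kernel $Q=Q_{k,n}$ from $\Omega_k$ to $M_n$ with
\begin{equation}\label{dom}
Q(x,\cdot)\le(1+C\delta_k)\,\mu_n(\,\cdot\mid\pi_k=x)
\end{equation}
and with the following property. For $F\in C^1(M_n)$, or $F\in\C$ if $n=\infty$, the function $QF$ is locally Lipschitz, and almost everywhere on $\Omega_k$
\begin{gather}
\Gamma_k(QF)\le(1+C\delta_k^\beta)\,Q\Gamma_n(F),\label{comm}\\
|\pp_\varphi QF-Q\pp_\varphi F|\le C\|\varphi\|_{C^1}\delta_k^\beta\,\big(Q\Gamma_n(F)\big)^{1/2}.\label{dir}
\end{gather}
\end{prp}

We record three consequences. By \eqref{dom} and \eqref{comm},
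\begin{equation}\label{int}
\frac12\int_{\Omega_k}\Gamma_k(QF)\dd\mu_k\le(1+C\delta_k^\beta)\E_n(F).
\end{equation}
Since $Q(x,\cdot)$ is a probability measure, \eqref{dom} also gives, for bounded $F$,
\begin{equation}\label{tv}
|QF(x)-\mu_n(F\mid\pi_k=x)|\le C\delta_k\|F\|_\infty,\qquad x\in\Omega_k.
\end{equation}
Finally, set $QF=0$ outside $\Omega_k$. Almost every loop has $\pi_k\gamma\notin B_k$ for all large $k$. So martingale convergence and \eqref{tv} yield
\begin{equation}\label{conv}
(Q_{k,\infty}F)\circ\pi_k\to F\qquad(k\to\infty)
\end{equation}
almost surely for bounded $F$. These operators are uniformly bounded on $L^2(\mu)$ by \eqref{dom}. Hence \eqref{conv} also holds in $L^2(\mu)$ for every $F\in L^2(\mu)$.

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Closability.} Let $F_l\in\C$ satisfy $F_l\to0$ in $L^2(\mu)$ and $DF_l\to\Phi$ in $L^2(\mu;\HH)$. Fix $k\geq k_0$ and write $Q=Q_{k,\infty}$. The sequence $QF_l$ tends to $0$ in $L^2(\Omega_k)$, and it is Cauchy in $H^1(\Omega_k)$ by \eqref{int}. So it tends to $0$ in $H^1(\Omega_k)$. Letting $l\to\infty$ in \eqref{dir} gives
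$$\|Q\langle\varphi,\Phi\rangle_\HH\|_{L^2(\mu_k)}\le C\|\varphi\|_{C^1}\delta_k^\beta\|\Phi\|_{L^2(\mu;\HH)}.$$
Now let $k\to\infty$. By \eqref{conv}, $\langle\varphi,\Phi\rangle_\HH=0$ almost surely for each $\varphi$, so $\Phi=0$. The chain rule for $D$ passes to the closure. As usual, it gives the Markov property and locality.

\emph{Quasi-regularity.} The core $\C$ consists of continuous functions, and the Fourier coefficients separate points. It remains to find compact sets whose complements have small capacity. We use a fractional Sobolev norm, as is classical on Wiener space. Put
$$V_r(\gamma)=\iint_{|s-s'|>r}\frac{|\gamma_s-\gamma_{s'}|^6}{|s-s'|^3}\dd s\,\dd s',\qquad V=\sup_{r>0}V_r.$$
Then $V_r\in\C$, and for $r'<r$
$$|\pp(V_{r'}-V_r)(s)|\le12\int_{|s-s'|\le r}|\gamma_s-\gamma_{s'}|^5|s-s'|^{-3}\dd s'.$$
By \eqref{tail}, the form norm of $V_{r'}-V_r$ is $O(r^{1/2})$. Thus $V\in\D(\E)$. The set $\{V>l\}$ is open and has capacity $O(l^{-2})$. Its complement is compact because $W^{1/3,6}\subset C^{1/6}$. This verifies \cite[Definition IV.3.1]{MR92}.
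\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $\E(1)=0$, the first two assertions follow from Theorem \ref{T1} and \cite[Chapters IV--VI]{MR92}. By the spectral theorem, $T_t$ converges strongly to the projection on $\{\E=0\}$. Homotopy classes are open and closed in $LM$ and the process is continuous, so their indicators belong to this space.

Conversely, let $\E(F)=0$. By truncation we may take $F$ bounded. Inequality \eqref{int} extends to $\D(\E)$. Hence $Q_{k,\infty}F$ has a version that is constant on each component of $\Omega_k$. In view of \eqref{conv} it suffices to prove the following. If $\gamma,\gamma'$ are homotopic and $\pi_k\gamma,\pi_k\gamma'\notin B_k$ for large $k$, then $\pi_k\gamma$ and $\pi_k\gamma'$ lie in the same component of $\Omega_k$ for large $k$.

The nearest point projection $\Pi$ onto $M$ is $2$-Lipschitz near $M$. Choose a smooth loop $\sigma$ uniformly close to $\gamma$. For $\lambda\in[0,1]$, the increments of $\Pi((1-\lambda)\gamma+\lambda\sigma)$ on the $k$-th lattice are at most $R_k/2+O(\delta_k)<R_k$. So $\pi_k\gamma$ is joined to $\pi_k\sigma$ in $\Omega_k$. Choose $\sigma'$ for $\gamma'$ in the same way. Along a smooth homotopy from $\sigma$ to $\sigma'$ all increments are $O(\delta_k)$, which joins $\pi_k\sigma$ to $\pi_k\sigma'$.
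\end{proof}

\section{A Gradient Estimate Across Scales}

For $o\in M$ we use the chart given by orthogonal projection onto $T_oM$, followed by a linear map that turns $g(o)$ into the identity. These charts have uniform size and uniformly bounded derivatives. In such a chart the reference measure is $\bar m(y)\dd y$ and the generator is $(2\bar m)^{-1}\mathrm{div}(\bar mA\,\pp)$. Here $A,\bar m$ are bounded in $C^\alpha$ and $A(0)=I$. Let $q_t$ be the standard heat kernel of $\R^d$.

\begin{lem}\label{heat}
For each $L\geq1$ there are $C_L,t_L>0$ such that, in any such chart, for $t\le t_L$ and $|x|,|y|\le L\sqrt{t\log(1/t)}$,
$$\Big|\frac{\bar m(0)p_t(x,y)}{q_t(x-y)}-1\Big|\le C_Lt^\beta,\qquad
\Big|\pp_x\log p_t(x,y)-\frac{y-x}{t}\Big|\le C_Lt^{\beta-1/2}.$$
\end{lem}

\begin{proof}
Constants in this proof may depend on $L$. Put $\vv=\beta/(4L^2)$ and $G_t(z)=t^{-d/2}\e^{-(1-\vv)|z|^2/2t}$. Choose a ball $U$ about $0$, of radius depending on $\vv$, on which $\rho(z,z')^2\ge(1-\vv/2)|z-z'|^2$ and $A^{-1}\ge(1-\vv/2)I$.

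For fixed $t$ we have $\mathrm{div}(\bar mA\,\pp p_t)=2\bar m\,\pp_tp_t$. Apply the interior $C^{1,\alpha}$ estimate \cite[Theorem 8.32]{GT} on balls of radius $2\sqrt t$, and use \eqref{gauss} with a smaller $\vv$. For small $t$ and $z,z'\in U$ we get
\begin{equation}\label{schauder}
p_t(z,z')+t^{\frac12}|\pp_zp_t(z,z')|+t^{\frac{1+\alpha}2}[\pp p_t(\cdot,z')]_{C^\alpha(B(z,\sqrt t))}\le CG_t(z-z').
\end{equation}

Let $\hat q_s$ be the Gaussian density with mean $y$ and covariance $sA(y)$. Take $\zeta\in C_c^\infty(U)$ equal to $1$ near $0$. The function
$$\Phi(s)=\int p_{t-s}(x,z)\zeta(z)\hat q_s(z)\bar m(z)\dd z$$
has limits $\bar m(y)p_t(x,y)$ at $s=0$ and $\hat q_t(x)$ at $s=t$. The two heat equations give
$$\Phi'(s)=\frac12\int\zeta\,\pp p_{t-s}\cdot\big(\bar mA-\bar m(y)A(y)\big)\pp\hat q_s
+\int\zeta\,p_{t-s}\big(\bar m-\bar m(y)\big)\pp_s\hat q_s+O(\e^{-c/t}).$$
The last term collects the integrals containing $\pp\zeta$. We have
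$$|z-y|^\alpha\big(s^{1/2}|\pp\hat q_s|+s|\pp_s\hat q_s|\big)(z)\le Cs^{\alpha/2}G_s(z-y),\qquad G_{t-s}*G_s=CG_t.$$
Integrating in $s$, we find that $w=\bar m(y)p_t(\cdot,y)-\hat q_t$ satisfies $|w|\le Ct^{\alpha/2}G_t(\cdot-y)$ on $B(x,\sqrt t)$. On this ball
$$G_t(\cdot-y)\le C\e^{\vv|x-y|^2/t}q_t(x-y)\le Ct^{-\beta}q_t(x-y).$$
Now use the interpolation inequality $|\pp w(x)|\le Ch^{-1}\sup_{B(x,h)}|w|+Ch^\alpha[\pp w]_{C^\alpha(B(x,h))}$ with $h=t^{1/2+\alpha/4}$, together with \eqref{schauder}. Since $\alpha^2/4=2\beta$,
$$|w(x)|\le Ct^{\alpha/2-\beta}q_t(x-y),\qquad|\pp w(x)|\le Ct^{\beta-1/2}q_t(x-y).$$
Replacing $A(y),\bar m(y)$ by $I,\bar m(0)$ causes relative errors $O(|y|^\alpha\log(1/t))$. Since $\alpha/2-\beta>\beta$, both claims follow.
\end{proof}

Fix $j$, put $\delta=\delta_{j+1}$, and let $x,z\in M$ with $|x-z|<R_j$. The midpoint of a bridge of duration $2\delta$ from $x$ to $z$ has law
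$$\nu_{x,z}(\dd y)=\frac{p_\delta(x,y)p_\delta(y,z)}{p_{2\delta}(x,z)}\,m(y)\dd y.$$
We truncate it. Let $\chi(r)=(1-(2r-1)_+^2)_+$. This function equals $1$ on $[0,\frac12]$, is concave and nonincreasing on $[0,1]$, and vanishes beyond $1$. Its square is $C^1$. With the midpoint and the norm of $\R^N$, put
$$\psi=\chi\Big(\frac{25}{R_j^2}\Big|y-\frac{x+z}2\Big|^2\Big),\qquad
\tilde\nu_{x,z}=\frac{\psi^2\,\nu_{x,z}}{\nu_{x,z}(\psi^2)}.$$
On the support of $\tilde\nu_{x,z}$,
\begin{equation}\label{supp}
|y-x|\vee|y-z|\le\tfrac7{10}R_j<R_{j+1}.
\end{equation}

\begin{lem}\label{mid}
If $K$ is large enough, there are $j_0,C$ such that $\nu_{x,z}(\psi<1)\le\delta^4$ for $j\ge j_0$. Moreover, for $f$ of class $C^1$ near the support of $\tilde\nu_{x,z}$,
\begin{equation}\label{one}
\Big|\nn_x\int f\,\dd\tilde\nu_{x,z}-\frac12\int\nn f\,\dd\tilde\nu_{x,z}\Big|
\le C\delta^\beta\Big(\int|\nn f|^2\dd\tilde\nu_{x,z}\Big)^{1/2}.
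\end{equation}
The same holds with $\nn_z$ in place of $\nn_x$.
\end{lem}

\begin{proof}
Work in the chart centred at the given point $x$.

\emph{The tail.} Let $K'>K$. On $\{|y-x|\le K'\sqrt{j\delta_j}\}$ and for large $j$, Lemma \ref{heat} shows that the density of $\nu_{x,z}$ is within a factor $2$ of the Gaussian density with mean $(x+z)/2$ and covariance $\frac\delta2I$. The midpoints in the chart and in $\R^N$ differ by $O(R_j^2)$. So this region contributes at most $C\e^{-cK^2j}$ to $\nu_{x,z}(\psi<1)$. By \eqref{gauss} and $\int p_\delta(y,z)m(y)\dd y=1$, its complement has mass at most $C\e^{(CK^2-cK'^2)j}$. Here $c,C$ do not depend on $K,K'$. Choosing first $K$ and then $K'$ large proves the first claim. We fix $K$ so large that \eqref{tail} also gives $\mu_j(B_j)\le\delta_j^5$ for large $j$.

\emph{A Poincar\'e inequality.} In the chart, the squared $\R^N$-distance to a point at distance $O(R_j)$ from $x$ is convex on a ball of radius $O(R_j)$. Hence $\psi$ is concave on its support, which is convex. Thus the density of $\tilde\nu_{x,z}$ is comparable to a Gaussian of covariance $\frac\delta2I$ multiplied by a log-concave function. The Brascamp--Lieb inequality \cite{BL76} and comparison of densities give
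\begin{equation}\label{poinc}
\mathrm{Var}_{\tilde\nu_{x,z}}(f)\le C\delta\int|\pp f|^2\dd\tilde\nu_{x,z}.
\end{equation}

\emph{The derivative.} Subtracting a constant, assume $\int f\dd\tilde\nu_{x,z}=0$ at the given $x$. Put $W=p_\delta(x,y)p_\delta(y,z)\psi^2$ and $\omega(y)=\bar m(0)/\bar m(y)=1+O(R_j^\alpha)$. Then $\pp_x\int f\dd\tilde\nu=\int f\,\pp_x\log W\dd\tilde\nu$. The measure $\omega\tilde\nu$ is a multiple of $W\dd y$, so we can integrate by parts without differentiating $\bar m$:
$$\int\omega\,\pp f\,\dd\tilde\nu=-\int f\,\omega\,\pp_y\log W\,\dd\tilde\nu.$$
Since $f$ has mean zero, it follows that
$$\pp_x\int f\dd\tilde\nu-\frac12\int\omega\,\pp f\dd\tilde\nu=\int f\,\Xi\,\dd\tilde\nu,\qquad
\Xi=\pp_x\log W+\frac\omega2\pp_y\log W-\frac{z-x}{2\delta}.$$
The leading terms given by Lemma \ref{heat} cancel, because
$$\frac{y-x}\delta+\frac{(x-y)+(z-y)}{2\delta}-\frac{z-x}{2\delta}=0.$$
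Hence $|\Xi|\le C\delta^{\beta-1/2}+CR_j^{-1}\psi^{-1}1_{\{\psi<1\}}$. By the tail bound, $\int|\Xi|^2\dd\tilde\nu\le C\delta^{2\beta-1}$. Now apply the Cauchy--Schwarz inequality and \eqref{poinc}. Replacing $\omega$ by $1$, and chart derivatives by $\nn$, costs $O(R_j^\alpha)\|\nn f\|_{L^2(\tilde\nu)}$. This proves \eqref{one}. The statement for $z$ follows by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{One step.} For $j\geq j_0$ and $f\in C^1(\Omega_{j+1})$ put
$$Q_jf(x)=\int f(x_0,y_0,x_1,y_1,\dots)\prod_i\tilde\nu_{x_i,x_{i+1}}(\dd y_i),\qquad x\in\Omega_j.$$
By \eqref{supp} this is well defined, and $Q_jf\in C^1(\Omega_j)$. The variable $x_i$ enters through $f$ and through two of the measures. Apply \eqref{one} to each of these, with the other midpoints frozen. This gives
\begin{equation}\label{step}
\nn_iQ_jf=Q_j\big(\nn_{2i}f+\tfrac12\nn_{2i-1}f+\tfrac12\nn_{2i+1}f\big)+O(\delta_j^\beta)(b_{2i-1}+b_{2i+1}).
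\end{equation}
Here $b_l=(Q_j\|\nn_lf\|^2)^{1/2}$, the norm being taken at the $l$-th point. By H\"older continuity of $a$,
$$\|\nn_iQ_jf\|_{x_i}\le(1+C\delta_j^\beta)\big(b_{2i}+\tfrac12b_{2i-1}+\tfrac12b_{2i+1}\big).$$
The square of the last bracket is at most $2b_{2i}^2+b_{2i-1}^2+b_{2i+1}^2$. Sum over $i$ and use $2\delta_j^{-1}=\delta_{j+1}^{-1}$ to obtain
$$\Gamma_j(Q_jf)\le(1+C\delta_j^\beta)Q_j\Gamma_{j+1}(f).$$
Next multiply \eqref{step} by $\varphi(i\delta_j)$ and sum. The value of $\varphi$ at a midpoint differs from the mean of its two neighbouring values by at most $\|\varphi\|_{C^1}\delta_j$. Also $\sum_lb_l\le(Q_j\Gamma_{j+1}(f))^{1/2}$. Therefore
$$|\pp_\varphi Q_jf-Q_j\pp_\varphi f|\le C\|\varphi\|_{C^1}\delta_j^\beta(Q_j\Gamma_{j+1}(f))^{1/2}.$$

\emph{Finite $n$.} Put $Q_{k,n}=Q_k\cdots Q_{n-1}$. Since $\sum_{j\geq k}\delta_j^\beta\le C\delta_k^\beta$, iteration gives \eqref{comm}. A telescoping sum, with \eqref{comm} and Jensen's inequality, gives \eqref{dir}. Without truncation the same construction produces $\mu_n(\cdot\mid\pi_k=x)$. The density of $Q_{k,n}(x,\cdot)$ with respect to this measure is at most $\prod_{j\ge k}(1-\delta_{j+1}^4)^{-2^j}\le1+C\delta_k$. This is \eqref{dom}.

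\emph{The case $n=\infty$.} As $n$ varies, these densities form a bounded martingale under $\mu(\cdot\mid\pi_k=x)$. Its limit defines a kernel $Q_{k,\infty}$ which satisfies \eqref{dom} and has marginals $Q_{k,n}$. For $F\in\C$, apply the finite case to $F_n=F\circ\iota_n$. By Lemma \ref{L0}, the functions $Q_{k,n}F_n$, $Q_{k,n}\Gamma_n(F_n)$ and $Q_{k,n}\pp_\varphi F_n$ converge boundedly and pointwise to their counterparts for $n=\infty$. The gradients of $Q_{k,n}F_n$ are uniformly bounded, so they converge weakly-$*$. Both \eqref{comm} and \eqref{dir} are convex in the gradient, and so pass to the limit.
\end{proof}

\section{Approximation of SHE}

Let $(a_n,m_n)\in\G$ converge uniformly to $(a,m)$. Let $j_n\in\mathbb N\cup\{\infty\}$ tend to $\infty$. Denote by $\E^n$ the form $\E_{j_n}$ built from $(a_n,m_n)$, and by $u^n$ its stationary diffusion. When $j_n<\infty$ we identify $M_{j_n}$ with its image in $\X$ under $\iota_{j_n}$. Let $u$ be the process of Theorem \ref{T2} for $(a,m)$, with initial law $\mu$.

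\begin{thm}\label{T3}
The processes $u^n$ converge in law to $u$ in $C([0,\infty)\times S^1;\R^N)$. For every $p\geq1$ and $|t-t'|\le1$, all these processes satisfy
\begin{equation}\label{kol}
\EE|u_t(s)-u_{t'}(s')|^{2p}\le C_p\big(|t-t'|^{1/2}+|s-s'|\big)^p.
\end{equation}
\end{thm}

\begin{Remark}\label{R3}
\begin{enumerate}
\item[$(i)$] Take $j_n=\infty$ and mollify the metric. Then $u$ is the limit of the processes of \cite{RWZZ17,RWZZ20}, whatever the mollification. The curvature of the approximations may diverge.
\item[$(ii)$] Take $(a_n,m_n)=(a,m)$ and $j_n=n$. Then $u^n$ is the Langevin dynamics of a nearest neighbour chain with action $-\sum_i\log p_{\delta_n}(x_i,x_{i+1})$. For this action the theorem gives the finite-dimensional approximation sought in \cite{RWZZ20}, where the piecewise geodesic action was considered. We do not address the identification with the solution of \cite{BGHZ}.
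\item[$(iii)$] On a flat torus with $m=\e^{-2V}$ and $V$ smooth, the ground state transform shows that $u$ is a stationary solution of
$$\pp_tu=\tfrac12\pp_s^2u+\tfrac14\nn\big(\Delta V-|\nn V|^2\big)(u)+\xi.$$
These solutions converge whenever $V_n\to V$ in $C^\alpha$. The limiting term $\nn\Delta V$ has regularity $\alpha-3$, and $|\nn V|^2$ need not exist.
\end{enumerate}
\end{Remark}

Let $\mu^n$ be the law of $u^n_0$ on $\X$. The heat kernels of $(a_n,m_n)$ are equicontinuous and the resolvents on $M$ converge. So the kernels converge to $p_t$ locally uniformly. With \eqref{tail}, this shows that the loop measures of $(a_n,m_n)$, and hence the $\mu^n$, converge weakly to $\mu$. Lemma \ref{L0} then gives
\begin{equation}\label{limsup}
\E^n(F)\to\E(F),\qquad F\in\C.
\end{equation}

We use convergence in varying $L^2$ spaces as in \cite{KS03}, but only for uniformly bounded sequences. Write $F_n\rightharpoonup F$ if $\int F_n\Phi\,\dd\mu^n\to\int F\Phi\,\dd\mu$ for all $\Phi\in C_b(\X)$. Write $F_n\to F$ if, in addition, the $L^2$ norms converge. Every uniformly bounded sequence has a weakly convergent subsequence, and the norm is weakly lower semicontinuous. Strong convergence means that $\|F_n-\Phi\|_{L^2(\mu^n)}\to\|F-\Phi\|_{L^2(\mu)}$ for all $\Phi\in C_b(\X)$. It is therefore preserved by sums and products. The inner product of a strongly and a weakly convergent sequence converges.

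\begin{lem}\label{liminf}
Suppose that $|F_n|\le1$, $F_n\rightharpoonup F$ and $\E^n(F_n)\le E$. Then $F\in\D(\E)$ and $\E(F)\le E$.
\end{lem}

\begin{proof}
Fix $k\ge k_0$. Put $\delta=\delta_k$ and $\pi^\theta\gamma=(\gamma_{\theta+i\delta})_i$. The numbers
$$\eta_k=\sup_\theta\|F-\mu(F\mid\pi^\theta)\|_{L^2(\mu)}$$
tend to $0$ as $k\to\infty$. This is clear for bounded Lipschitz $F$, and follows by density in general.

\emph{From loops to the lattice.} Let $\Theta(x)=\prod_i\chi(2|x_{i+1}-x_i|/R_k)$. It is Lipschitz, has compact support in $\Omega_k$, and equals $1$ outside $B_k$. Since $\Gamma_k(\Theta)\le C\delta^{-3}1_{B_k}$, we have $\E_k(\Theta)\le C\delta^2$, uniformly over $\G$.

A superscript $n$ will denote objects built from $(a_n,m_n)$. Put $f_n=\Theta\,Q^n_{k,j_n}F_n\in H^1(M_k)$. By \eqref{int}, extended to the closed forms, and by \eqref{tv},
$$\E^n_k(f_n)^{1/2}\le(1+C\delta^\beta)E^{1/2}+C\delta,\qquad
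\|f_n\circ\pi^0-\mu^n(F_n\mid\pi^0)\|_{L^2(\mu^n)}\le C\delta.$$
On the compact manifold $M_k$ the densities and the metrics converge uniformly. So a subsequence of $f_n$ converges weakly in $H^1(M_k)$ to some $f$ with $\E_k(f)\le\liminf\E_k^n(f_n)$. Testing the second inequality against continuous functions of $\pi^0$ gives $\|f\circ\pi^0-\mu(F\mid\pi^0)\|_{L^2(\mu)}\le C\delta$.

If $\theta$ is a dyadic rational, then $\mu^n$ and $\E^n$ are invariant under rotation by $\theta$ for large $n$. So the same argument applies to $\pi^\theta$. After smoothing on $M_k$, we obtain $f_\theta\in C^\infty(M_k)$ with
\begin{equation}\label{ftheta}
\E_k(f_\theta)^{1/2}\le(1+C\delta^\beta)E^{1/2}+C\delta,\qquad
\|f_\theta\circ\pi^\theta-F\|_{L^2(\mu)}\le\eta_k+C\delta.
\end{equation}
Rotations act unitarily and strongly continuously on $L^2(\mu)$. Choose a dyadic $h>0$ such that rotations by at most $h$ move $F$ by at most $\delta$. Redefine $f_\theta=f_{h\lfloor\theta/h\rfloor}$. Then $\theta\mapsto f_\theta$ is a step function, and \eqref{ftheta} holds for all $\theta$ with a larger $C$.

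\emph{From the lattice to loops.} Extend each $f_\theta$ smoothly to the ambient space and put
$$\Phi_k(\gamma)=\frac1\delta\int_0^\delta f_\theta(\pi^\theta\gamma)\,\dd\theta.$$
Each $s\in S^1$ is uniquely of the form $\theta+i\delta$ with $\theta\in[0,\delta)$. Hence $\Phi_k\in\C$, with
$$D\Phi_k(\gamma)(\theta+i\delta)=\delta^{-1}\nn_if_\theta(\pi^\theta\gamma).$$
Since every $\pi^\theta$ has law $\mu_k$, we get the identity
$$\E(\Phi_k)=\frac1\delta\int_0^\delta\E_k(f_\theta)\,\dd\theta.$$
By \eqref{ftheta}, $\Phi_k\to F$ in $L^2(\mu)$ and $\limsup_k\E(\Phi_k)\le E$. A closed form is lower semicontinuous, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Finite-dimensional distributions.} Let $\Phi_n\to\Phi$ be uniformly bounded. Let $G^n$ and $G$ be the resolvents at $1$. The function $F_n=G^n\Phi_n$ is bounded by $\sup|\Phi_n|$ and minimises
$$J_n(F)=\E^n(F)+\|F\|^2_{L^2(\mu^n)}-2\langle\Phi_n,F\rangle_{L^2(\mu^n)}.$$
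Define $J$ in the same way from $\E$ and $\Phi$. Along a subsequence, $F_n\rightharpoonup F$. By Lemma \ref{liminf} and \eqref{limsup},
$$J(F)\le\liminf J_n(F_n)\le\limsup J_n(F_n)\le\inf_\C J=\min_{\D(\E)}J.$$
So $F=G\Phi$ and $J_n(F_n)\to J(F)$. The energy and the norm are each lower semicontinuous, so the norms converge. Thus $G^n\Phi_n\to G\Phi$.

By iteration the same holds for polynomials in $G^n$. The semigroup $T^n_t$ is obtained by applying to $G^n$ the continuous function $r\mapsto\e^{-t(1/r-1)}$ on $[0,1]$. By the Weierstrass theorem, $T_t^n\Phi_n\to T_t\Phi$. Alternating this with multiplication by functions in $C_b(\X)$, and using the Markov property, gives convergence of the finite-dimensional distributions.

\emph{Tightness.} For $t=t'$, \eqref{kol} follows from \eqref{tail}. Otherwise put $\ell=|t-t'|^{1/2}$, and let $F(\gamma)$ be a coordinate of $\ell^{-1}\int_s^{s+\ell}\gamma_r\dd r$. Its square field is at most $\Lambda/\ell$, both on $LM$ and, by Lemma \ref{L0}, on every lattice. The Lyons--Zheng decomposition (\cite[Theorem 5.7.1]{FOT94}, with the transfer method of \cite[Chapter VI]{MR92}) writes $F(u^n_t)-F(u^n_{t'})$ as half the difference of a forward and a backward martingale increment. Each has quadratic variation at most $\Lambda|t-t'|/\ell=\Lambda\ell$. So the $2p$-th moment of this increment is at most $C_p\ell^p$. By \eqref{tail}, the same bound holds for $F(u^n_t)-F(\text{constant loop at }u^n_t(s))$. This proves \eqref{kol}, and Kolmogorov's criterion gives tightness.
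\end{proof}

\section{Bounded Measurable Metrics}

Let $\T=\R/2\pi\Z$. Let $\W$ be the set of measurable $w:\T\to[\frac1{25},25]$. It is a complete metric space under the $L^1$ distance. For $w\in\W$ give $\T^2$ the metric
$$g_w=w(x^1)\big((\dd x^1)^2+(\dd x^2)^2\big)$$
and its volume $w\,\dd x$. The generator is $(2w)^{-1}\Delta$. Condition \eqref{ell} holds, so the loop measure $\mu_w$ and the form $(\E_w,\C)$ are defined as in Section 2.

\begin{thm}\label{T4}
\begin{enumerate}
\item[$(1)$] For all $w$ in a residual subset of $\W$, the form $(\E_w,\C)$ is not closable. Equivalently, it is not closable on $\F C^1_b$.
\item[$(2)$] There are smooth $w_n\in\W$ with $|\{w_n\ne1\}|\to0$ such that $\mu_{w_n}$ converges weakly to the flat loop measure, while the first coordinate $X^n$ of the stationary SHE for $g_{w_n}$ satisfies, for every $t>0$,
$$\sup_s\mathrm{dist}\big(X^n_t(s),X^n_0(s)\big)\to0\quad\text{in probability.}$$
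\end{enumerate}
\end{thm}

The mechanism is as follows. A fine oscillation of $w$ does not affect the limiting loop measure, but it slows the string down. Oscillations can be nested only while the values of $w$ stay in a fixed interval. The accumulated slowdown $R$, as a function of the value $v$ of $w$, obeys $\pp_tR\ge\frac14v^2R''+cR$. By Hardy's inequality, growth on a bounded interval requires $c>\frac1{16}$. We shall obtain $c>\frac17$.

Write $X$ for the first coordinate of a loop. Let $\Sc\subset\C$ be the algebra of smooth functions of finitely many integrals
$$\int_{S^1}h(s,X_{s+\sigma_1},\dots,X_{s+\sigma_q})\dd s,\qquad h\text{ smooth}.$$
For $F\in\Sc$ we regard $DF(s)$ as a scalar. It is bounded and continuous in $s$ and the loop. For a positive continuous function $R(x^1,v)$, put
\begin{equation}\label{root}
\begin{aligned}
\E_{w,R}(F)&=\frac12\iint\frac{DF(s)^2}{w(X_s)R(X_s,w(X_s))}\dd s\,\dd\mu_w\\
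&=\frac1{2Z_w}\int_{S^1}\dd s\int_{\T^2}\frac{\dd x}{R(x^1,w(x^1))}\int DF(s)^2\,\dd P^{x,s}_w.
\end{aligned}
\end{equation}
Here $P^{x,s}_w$ is the bridge measure of total mass $p^w_1(x,x)$ on loops with $\gamma_s=x$. In the second line the factor $1/w$ has cancelled against the volume. Note that $\E_{w,1}=\E_w$.

\begin{lem}\label{weak}
Suppose that $w_n\to w$ weakly-$*$ in $\W$. Then the heat kernels converge locally uniformly. The bridge measures converge weakly, also along convergent endpoints and positive durations. Moreover $\mu_{w_n}\to\mu_w$ weakly, and $\E_{w_n}(F)\to\E_w(F)$ for $F\in\Sc$.
\end{lem}

\begin{proof}
For continuous $f$ and $r>0$, the resolvent $h_n$ solves $rw_nh_n-\frac12\Delta h_n=w_nf$. It is bounded in $H^2$, so it converges to the unique solution for $w$. This identifies all limits of the equicontinuous family of heat kernels. The bridges are tight by \eqref{gauss}, and their marginals converge. The last two claims follow by conditioning on $\gamma_s$, as in \eqref{root}.
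\end{proof}

We first solve the cell problem to second order. For small $\vv\geq0$, let $Y,Y'$ be independent diffusions on $\R$ with generator $\frac12(1+\vv\cos y)^{-1}\pp_y^2$, both started at $y$. Let $v\in[\frac1{24},24]$ and $\tau\in[7,9]$, and let $R\ge\frac12$ be a smooth function on $[\frac1{25},25]$. Put
\begin{equation}\label{coef}
A=\frac{vR'(v)}{R(v)},\qquad\kappa=\e^{-\tau/8},\qquad B=-\frac{\tau\kappa}{4(1-\kappa^2)},\qquad c(\tau)=\frac{\tau^2}{64(\e^{\tau/4}-1)},
\end{equation}
and
$$H=1+\vv(A\cos y+B\,\Upsilon),\qquad
\Upsilon=\frac12\cos\frac{y+Y_\tau}2+\frac12\cos\frac{y+Y'_\tau}2-\kappa\cos y.$$
Write $\langle\cdot\rangle$ for the expectation followed by the average over $y\in[0,2\pi]$.

\begin{lem}\label{cell}
As $\vv\to0$, uniformly in $v,\tau$ and for $R$ bounded in $C^3$,
$$\Big\langle\frac{H^2}{R(v(1+\vv\cos y))}\Big\rangle^{-1}
=R(v)+\vv^2\Big(\frac14v^2R''(v)+c(\tau)R(v)\Big)+O(\vv^3).$$
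\end{lem}

\begin{proof}
Realise $Y$ by $\dd Y=(1+\vv\cos Y)^{-1/2}\dd W$. Then $Y_r=y+W_r+O(\vv)$ in $L^2$. The function $h(r,z)=\e^{-(\tau-r)/8}\cos\frac{y+z}2$ solves $\pp_rh+\frac12\pp_z^2h=0$. It\^o's formula gives
$$\EE_y\Upsilon=\frac\vv8\int_0^\tau\EE_y\frac{h(r,Y_r)\cos Y_r}{1+\vv\cos Y_r}\,\dd r=O(\vv).$$
The average of $\cos(y+W_r/2)\cos(y+W_r)$ over $y$ is $\frac12\cos(W_r/2)$, whose expectation is $\frac12\e^{-r/8}$. Using this, and the independence of $Y$ and $Y'$, we find
$$\langle\Upsilon\rangle=\frac{\vv\tau\kappa}{16}+O(\vv^2),\qquad\langle\Upsilon^2\rangle=\frac{1-\kappa^2}4+O(\vv).$$
Taylor's formula gives
$$\frac{R(v)}{R(v(1+\vv\cos y))}=1-\vv A\cos y+\vv^2\Big(A^2-\frac{v^2R''(v)}{2R(v)}\Big)\cos^2y+O(\vv^3).$$
Multiply by $H^2$ and average. The terms containing $A^2$ add up to $\vv^2A^2(\frac12-1+\frac12)=0$. What remains is
$$1+\vv^2\Big(-\frac{v^2R''(v)}{4R(v)}+\frac{B\tau\kappa}8+\frac{B^2(1-\kappa^2)}4\Big)+O(\vv^3).$$
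The two terms containing $B$ add up to $-c(\tau)$. Taking reciprocals proves the lemma.
\end{proof}

Since $c(8)=1/(\e^2-1)>\frac17$, we can fix an open interval $\mathcal J\subset[7,9]$ on which $c\ge\frac17$. The function
$$U_0(v)=\sqrt v\,\cos(\tfrac12\log v)$$
satisfies $v^2U_0''=-\frac12U_0$ and $U_0(1)=1$. It takes values in $[0,5]$ on $\mathcal I=[\e^{-\pi},\e^\pi]\subset(\frac1{24},24)$, and it is negative just outside $\mathcal I$.

Fix $T>0$ and a smooth $\zeta:\T\to[0,1]$. Multiplying $U_0$ by a cutoff, we get a smooth $U$ which equals $U_0$ on an open neighbourhood $\mathcal I'\subset(\frac1{24},24)$ of $\mathcal I$ and satisfies $-\frac1{2T}\le U\le0$ outside $\mathcal I$. Take a smooth $\eta$ with values in $[0,1]$, equal to $1$ on $\mathcal I$ and supported in $\mathcal I'$. For $0\le t\le T$ and $x\in\T$ define
$$R_t(x,v)=1+t\zeta(x)^2U(v)\ge\tfrac12.$$
For $v\in\mathcal I'$ and $\tau\in\mathcal J$,
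$$\tfrac14v^2\pp_v^2R_t+c(\tau)R_t\ge\tfrac17+\big(\tfrac17-\tfrac18\big)t\zeta^2U\ge\tfrac{15}{112}>\tfrac18.$$
Choose $\vv_0\le\frac1{25}$ small, such that $T$ is an integer multiple of $t_0=\vv_0^2/40$. Apply Lemma \ref{cell} with $R=R_t(x,\cdot)$ and $\vv=\vv_0\zeta(x)\eta(v)$. For $\tau\in\mathcal J$ and $t\le T-t_0$ it gives
\begin{equation}\label{gain}
\Big\langle\frac{H^2}{R_t(x,v(1+\vv\cos y))}\Big\rangle^{-1}\ge R_t(x,v)+\frac{\vv^2}8\ge R_{t+t_0}(x,v).
\end{equation}
The second inequality uses $U\le5$ on $\mathcal I$ and $U\le0$ elsewhere. If $v\notin\mathcal I'$, then $\vv=0$ and the first inequality is trivial. So \eqref{gain} holds for all $v\in[\frac1{25},25]$.

\begin{lem}\label{iter}
Let $w\in\W$ be smooth and $t\le T-t_0$. For even integers $\lambda>0$ put
$$w_\lambda(x)=w(x)\big(1+\vv(x)\cos\lambda x\big),\qquad\vv(x)=\vv_0\zeta(x)\eta(w(x)).$$
Then $w_\lambda\in\W$. For every $F\in\Sc$ there are $F_\lambda\in\Sc$ with $\|F_\lambda-F\|_\infty\to0$ and
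$$\limsup_{\lambda\to\infty}\E_{w_\lambda,R_t}(F_\lambda)\le\E_{w,R_{t+t_0}}(F).$$
\end{lem}

\begin{proof}
We have $w_\lambda\in\W$ because $\vv\le\frac1{25}$, and $\vv$ vanishes unless $w\in(\frac1{24},24)$. Also $w_\lambda\to w$ weakly-$*$.

\emph{The corrector.} Choose a finite smooth partition of unity $(\omega_l)$ on $\T$ and numbers $\tau_l$ with $\tau_l/w\in\mathcal J$ on $\supp\omega_l$. Define $A(x),B_l(x),\kappa_l(x)$ by \eqref{coef}, with $v=w(x)$, $R=R_t(x,\cdot)$ and $\tau=\tau_l/w(x)$. Write $X_s^{\pm l}=X_{s\pm\tau_l/\lambda^2}$. With all amplitudes evaluated at $X_s$, put
$$F_\lambda=F+\frac1\lambda\sum_l\int_{S^1}DF(s)\,\omega_l\,\vv\Big[(A-B_l\kappa_l)\sin\lambda X_s+B_l\sin\frac{\lambda(X_s+X_s^{+l})}2\Big]\dd s.$$
Since $\lambda$ is even, $F_\lambda\in\Sc$. Clearly $F_\lambda-F=O(1/\lambda)$.

In $DF_\lambda$, the terms in which the derivative does not fall on a sine are $O(1/\lambda)$. Differentiating in $X^{+l}$ produces a term whose amplitudes are evaluated at $s-\tau_l/\lambda^2$, and we move them to $s$ by continuity. Therefore
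$$DF_\lambda(s)=DF(s)\sum_l\omega_l(X_s)H_{l,\lambda}(s)+o(1),$$
where
$$H_{l,\lambda}(s)=1+\vv\Big[(A-B_l\kappa_l)\cos\lambda X_s+\frac{B_l}2\sum_\pm\cos\frac{\lambda(X_s+X_s^{\pm l})}2\Big].$$
The error is bounded, and it tends to $0$ uniformly on compact sets of loops. By tightness it does not affect the limit of the energy. By convexity we may bound $(\sum_l\omega_lH_{l,\lambda})^2$ by $\sum_l\omega_lH_{l,\lambda}^2$.

\emph{The limit.} Fix $s$ and $l$. Let $x_\lambda\to x$ in $\T^2$, with $\lambda x^1_\lambda\to y$ modulo $2\pi$. Cut a loop under $P^{x_\lambda,s}_{w_\lambda}$ at the times $s\pm\tau_l/\lambda^2$. By the Markov property and symmetry, this measure consists of two independent diffusions started at $x_\lambda$ and run for time $\tau_l/\lambda^2$, joined by the unnormalised bridge between their endpoints. The two short pieces shrink to $x$. By Lemma \ref{weak}, the joining bridge converges to $P^{x,s}_w$, whatever the rescaled endpoints are.

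The first coordinate of the diffusion is autonomous, with generator $(2w_\lambda)^{-1}\pp^2$. After space is multiplied by $\lambda$ and time by $\lambda^2$, its coefficient converges locally uniformly to that of $Y$ slowed down by the factor $w(x^1)$. Hence the pair $y+\lambda(X_s^{\pm l}-X_s)$ converges in law to $(Y_\tau,Y'_\tau)$, with $\tau=\tau_l/w(x^1)$, and is asymptotically independent of the loop. It follows that
$$\frac{\int DF(s)^2H_{l,\lambda}(s)^2\,\dd P^{x_\lambda,s}_{w_\lambda}}{R_t(x^1_\lambda,w_\lambda(x^1_\lambda))}
\longrightarrow\Phi(x,y):=\frac{\EE_yH^2\;\int DF(s)^2\dd P^{x,s}_w}{R_t\big(x^1,w(x^1)(1+\vv(x^1)\cos y)\big)}.$$
The function $\Phi$ is continuous, and the sequence $x_\lambda$ was arbitrary. So the left side, as a function of the base point $x$, differs from $\Phi(x,\lambda x^1)$ by $o(1)$ uniformly. Integrate against $\omega_l\,\dd x\,\dd s$ as in \eqref{root}. In the limit $\Phi$ is averaged over $y$, and $Z_{w_\lambda}\to Z_w$. Now \eqref{gain} and $\sum_l\omega_l=1$ give the claim.
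\end{proof}

\begin{prp}\label{freeze}
Let $w\in\W$ be smooth, $F_1,\dots,F_q\in\Sc$ and $r>0$. There are a smooth $w'\in\W$ and $F'_1,\dots,F'_q\in\Sc$ with
$$|\{w'\ne w\}|<r,\qquad\|F_i'-F_i\|_\infty<r,\qquad\E_{w'}(F'_i)<r.$$
\end{prp}

\begin{proof}
Choose a smooth staircase map $\Psi:\T\to\T$, uniformly close to the identity, whose derivative vanishes outside a finite union $S$ of closed intervals with $|S|<r/2$. We can arrange that $\tilde F_i(X)=F_i(\Psi\circ X)$ is uniformly within $r/2$ of $F_i$. Then $\tilde F_i\in\Sc$, and $D\tilde F_i(s)=0$ unless $X_s\in S$.

Take $\zeta$ equal to $1$ on $S$ with $|\supp\zeta|<r$, and put $\tilde w=\zeta+(1-\zeta)w$. On $S$ we have $\tilde w=1$ and $R_T(\cdot,1)=1+T$. Hence
$$\E_{\tilde w,R_T}(\tilde F_i)=\frac{\E_{\tilde w}(\tilde F_i)}{1+T}<\frac r2$$
for all $i$, once $T$ is large. Fix such a $T$, and then $U,\eta,\vv_0$ as above. Starting from $\tilde w$ and the $\tilde F_i$, apply Lemma \ref{iter} successively for $t=T-t_0,T-2t_0,\dots,0$. At each step take $\lambda$ so large that all errors, in the uniform norm and in the energy, are below $rt_0/(2T)$. The weight changes only on $\supp\zeta$. Since $R_0=1$, the final weight and functions have the required properties.
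\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
$(1)$ Let $F=\int\cos X_s\,\dd s$. Let $O_n$ be the set of $w\in\W$ for which some $F_n\in\Sc$ satisfies $\|F_n-F\|_\infty<1/n$ and $\E_w(F_n)<1/n$. It is open by Lemma \ref{weak} and dense by Proposition \ref{freeze}. For $w\in\bigcap_nO_n$, the sequence $F-F_n$ tends to $0$ uniformly, while its gradient tends to $DF\neq0$ in $L^2(\mu_w;\HH)$. So the form is not closable.

$(2)$ Enumerate as $(F_i)$ the Fourier coefficients of $\cos X$ and $\sin X$. Apply Proposition \ref{freeze} to $w=1$, to $F_1,\dots,F_n$ and to $r=1/n$, and call the resulting weight $w_n$. The loop measures converge by Lemma \ref{weak}. For the stationary process and $F'\in\Sc$,
$$\EE|F'(u_t)-F'(u_0)|^2=2\langle F',F'-T_tF'\rangle_{L^2(\mu_{w_n})}\le2t\,\E_{w_n}(F').$$
Hence $F_i(X^n_t)-F_i(X^n_0)\to0$ in $L^2$ for every $i$. The pairs $(X^n_0,X^n_t)$ are tight in the uniform topology by \eqref{tail}, and the $F_i$ separate loops in $\T$. So every limit law of these pairs is concentrated on the diagonal.
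\end{proof}

\begin{Remark}
Theorems \ref{T1}, \ref{T3} and \ref{T4} locate the threshold in the H\"older scale. They leave open the metrics that are continuous but not H\"older continuous. Our counterexample needs oscillations of a fixed size at all small scales, so it does not apply to them.
\end{Remark}

\end{document}
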